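\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\les}{\lesssim}
\newcommand{\I}{\mathcal I}
\newcommand{\U}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\uL}{\underline L}
\newcommand{\ula}{\underline\lambda}
\newcommand{\ua}{u_{\rm app}}
\DeclareMathOperator{\sech}{sech}

\title[Exact critical lifespan on asymptotically flat space-times]{The exact lifespan for the critical semilinear wave equation on asymptotically flat space-times}
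\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider semilinear wave equations with the critical power $p=1+\sqrt2$ and data of size $\ep$, on $(1+3)$-dimensional nonstationary asymptotically flat space-times that satisfy a weak local energy estimate. We prove existence up to time $\exp(c\ep^{-p(p-1)})$, which improves the known bound $\exp(c\ep^{-2\sqrt2})$ and is optimal. For the nonlinearity $|u|^p$ we also find the constant. On Schwarzschild and slowly rotating Kerr space-times, outside nontrapping obstacles, and on all such space-times without boundary, the lifespan $T_\ep$ satisfies $\ep^{p(p-1)}\log T_\ep\to\tau_*$. Here $\tau_*$ is the blow-up time of a conformally invariant equation on $\Sp^2$, whose initial value is determined by the radiation field of the data.
\end{abstract}

\maketitle

\section{Introduction}

John \cite{J79} showed that $1+\sqrt2$ is the critical power for small solutions of $(\pa_t^2-\Delta)u=|u|^p$ on $\R^{1+3}$. Let $T_\ep$ be the lifespan for data of size $\ep$. Below the critical power, Lindblad \cite{Ld} determined the asymptotics of $T_\ep$. At the critical power, Zhou \cite{Zh} proved
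\begin{equation}\label{flat}
c\,\ep^{-p(p-1)}\le\log T_\ep\le C\ep^{-p(p-1)},\qquad p(p-1)=2+\sqrt2;
\end{equation}
see also Lindblad and Sogge \cite{LS} for the lower bound.

This paper concerns the corresponding problem
\begin{equation}\label{nlw}
-\Box_gu=F_p(u),\qquad (u,\pa_tu)|_{t=0}=(u_0,u_1),
\end{equation}
on an asymptotically flat space-time $(M,g)$. We assume that $F_p\in C^2(\R)$ and $|F_p^{(k)}(u)|\les|u|^{p-k}$ for $|u|\le1$, $k\le2$. For $p>1+\sqrt2$, small solutions are global under a local energy assumption \cite{LMSTW,MW}. Under the same assumption, Wang \cite{W} obtained the sharp lower bound of the lifespan for $2\le p<1+\sqrt2$, and for the critical quadratic problem in four dimensions. The three dimensional critical case was the one left with a gap. There he proved $\log T_\ep\gtrsim\ep^{-2\sqrt2}$ for metrics that are stationary and split near infinity, and $\log T_\ep\gtrsim\ep^{-\sqrt2}$ in general. Dai, Fang and Wang \cite{DFW} extended the exponent $2\sqrt2$ to general metrics, including slowly rotating Kerr. This is the best lower bound that we know of.

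The upper bound in \eqref{flat} is known on some asymptotically Euclidean manifolds \cite{WY,LW1}. Lai and Zhou \cite{LZ} proved it on Schwarzschild space-time for nonnegative data, and left its optimality open. On Kerr space-time, Liu and Wang \cite{LW2} proved blow-up for subcritical powers, with data whose shape depends on $\ep$.

Our first result is the lower bound in \eqref{flat} on every space-time considered in \cite{W}. Our second result identifies $\lim\ep^{p(p-1)}\log T_\ep$. It is a counterpart of the formula of John and H\"ormander for quasilinear equations \cite{J87,Ho} (see \cite{KK} for exterior domains), and to our knowledge it is new even in Minkowski space. It includes blow-up at the critical power on Kerr space-time.

The mechanism is as follows. The part of the nonlinearity in $r\simeq2^j$ emits a wave of wavelength about $2^j$ and size $\ep^p$. Waves of different wavelengths add in $\ell^p$, so that up to time $T$ their total size is $\ep^p(\log T)^{1/p}$. The two earlier exponents correspond to adding them in $\ell^2$ and in $\ell^1$. For the constant, we show that $|u|^p$, seen at scale $2^j$, is close to a measure $\ep^pr^{-p}A(\om)\de_{t=r}$ on the light cone. The wave emitted by this measure can be computed, and it increases $A$ at later scales. This gives a closed equation for $A$.

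\section{Notation and setup}

\subsection{Notation}
Throughout, $p=1+\sqrt2$, $\kappa=p(p-1)$ and $p'=p/(p-1)$. We often use
\begin{equation}\label{num}
p-2=1/p,\qquad 3-p=1/p',\qquad 2-2p'+1/p=-1 .
\end{equation}
We write $x=r\om$, $\pa=(\pa_t,\nabla)$ and $I_j=[2^j,2^{j+1})$. The rotation fields are denoted by $\Omega$, and $Y=(\nabla,\Omega)$, $Z=(\pa,\Omega)$. An expression such as $\|Z^{\le2}u\|$ means $\sum_{|a|\le2}\|Z^au\|$, and $L^\alpha L^\be=L^\alpha_tL^\be_x$. We fix a smooth nondecreasing $\chi$ with $\chi(r)=0$ for $r\le1/2$ and $\chi(r)=1$ for $r\ge1$.

\subsection{Space-times}
The setting is that of \cite{W}. Let $M=[0,\infty)\times(\R^3\setminus\mathcal K)$, where $\mathcal K$ is empty, or compact with smooth boundary and connected complement. The metric $g$ is smooth and Lorentzian, with bounded inverse and uniformly spacelike slices $\{t=\text{const}\}$. With $m$ the Minkowski metric, we assume
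\begin{equation}\tag{H1}
g=m+g_1+g_2,\qquad\sum_{j\ge0}2^{j(|a|+i-1)}\|\pa^ag_i\|_{L^\infty(\jr\simeq2^j)}<\infty
\end{equation}
for $i=1,2$ and all $a$, where $g_1$ is radial:
$g_1=\tilde g_{00}dt^2+2\tilde g_{01}dtdr+\tilde g_{11}dr^2+\tilde g_{22}r^2d\om^2$, with coefficients depending on $(t,r)$.

We may then choose a positive function $\de(r)$ such that $|\pa^ag_i|\les\de(r)\jr^{1-i-|a|}$ for $|a|\le4$,
\[
\eta(r):=\int_r^\infty\de(\rho)\frac{d\rho}{\langle\rho\rangle}<\infty,\qquad
\frac{\de(r)}{\de(\rho)}\les\max\Big(\frac{\jr}{\langle\rho\rangle},\frac{\langle\rho\rangle}{\jr}\Big)^{1/4}.
\]
In particular $\de\les\eta\to0$ at infinity. We fix a large $R=2^{j_0}$ and put
\[
\psi=\chi(r/R),\quad g_0=m+\chi(2r/R)(g-m),\quad P=-\Box_g,\quad P_0=-\Box_{g_0}.
\]
Thus $g_0$ is a small perturbation of $m$ on $[0,\infty)\times\R^3$, and it equals $g$ on the support of $\psi$.

\subsection{Local energy assumption}
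On a timelike boundary we impose the Dirichlet condition, together with the usual compatibility conditions on the data. On an outflow boundary, such as one inside a black hole, we impose nothing. The linear problem is understood to be well posed. For a fixed $R_1$ (with $R\ge4R_1$), let
\begin{align*}
\|u\|_{LE_g}=\|\pa u\|_{L^\infty L^2}&+\sup_{j\ge0}2^{-j/2}\|\pa u\|_{L^2L^2(\jr\simeq2^j,\,r\ge R_1)}\\
&+\sup_{j\ge0}2^{-3j/2}\|u\|_{L^2L^2(\jr\simeq2^j)}.
\end{align*}
As in \cite{W}, we assume that solutions of $Pu=F$ satisfy, for $k\ge0$,
\begin{equation}\tag{H2}
\|\pa^{\le k}u\|_{LE_g}\les\|u_0\|_{H^{k+1}}+\|u_1\|_{H^k}+\|\pa^{\le k}F\|_{L^1L^2}.
\end{equation}
By \cite[Theorem 5.9]{W}, (H1) and (H2) imply
\begin{equation}\label{ZLE}
\|Z^{\le2}u\|_{LE_g}\les\|Y^{\le2}u_0\|_{H^1}+\|Y^{\le2}u_1\|_{L^2}+\|Z^{\le2}F\|_{L^1L^2}.
\end{equation}
By causality these estimates hold uniformly on the intervals $[0,T]$, $T\ge1$.

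Solutions of \eqref{nlw} are taken with $\pa^{\le3}u\in C_tL^2_x$. By the standard local theory, they continue as long as this norm is bounded.

\subsection{The radiation field and the limiting equation}
Write $m+\chi(2r/R)g_1=\mathfrak h+\tilde r^2d\om^2$, where $\mathfrak h$ is a metric in $(t,r)$. Let $L=\pa_r+\lambda\pa_t$ and $\uL=\pa_r-\ula\pa_t$ be its null directions. The functions $\lambda-1$, $\ula-1$ and $\tilde r/r-1$ obey the same bounds as $g_1$.

Let $\Gamma(t,r)=\exp\int_r^\infty\pa_t\lambda\,d\rho$, the integral being taken along the integral curve of $L$ through $(t,r)$. Since $L\Gamma=-\lambda_t\Gamma$, the form $\Gamma(dt-\lambda dr)$ is closed. Let $q(t,r)$ be its primitive with $q(0,0)=0$. The flows of $L$ and $\uL$ have Jacobians comparable to $1$, and differentiation under the integral gives
\begin{equation}\label{q1}
Lq=0,\qquad|q_t-1|+|q_r+1|\le\min(C\eta(r),\tfrac14),\qquad|\pa^2_{t,r}q|\les\de(r)/\jr .
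\end{equation}
It follows that $2^{-j}q(2^jt,2^jr)\to t-r$ locally uniformly, and that
\begin{equation}\label{q2}
|g_0(dq,dq)|+|\Box_{g_0}q-2q_r/r|\les\de(r)/r .
\end{equation}
In Minkowski space $q=t-r$.

Let $(f_0,f_1)\in H^3\times H^2$ have bounded support, and let $v$ solve $Pv=0$ with these data. We show in Proposition \ref{rad} that $rv$ converges along the rays $q=s$ to a \emph{radiation field} $U(s,\om)\in L^p(\R;H^2(\Sp^2))$. Define
\[
\I A(\om)=\frac1{4\pi}\int_{\Sp^2}(1-\om\cdot\om')^{p-3}A(\om')\,d\om'.
\]
The \emph{limiting equation} is the following ordinary differential equation in $C(\Sp^2)$:
\begin{equation}\label{ode}
\pa_\tau A=(\I A)^p,\qquad A(0,\om)=A_0(\om):=\int_\R|U(s,\om)|^p\,ds .
\end{equation}
We denote its maximal time of existence by $\tau_*\in(0,\infty]$.

\section{Main results}

Set $E[u_0,u_1]=\|Y^{\le2}u_0\|_{H^1}+\|Y^{\le2}u_1\|_{L^2}+\|\psi\Omega^{\le2}u_1\|_{\dot H^{-1/2-1/p}}$. This is controlled by the norm used in \cite[Theorem 6.1]{W}.

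\begin{thm}\label{main1}
Assume {\rm(H1)} and {\rm(H2)}. There are $c,C,\ep_0>0$ such that, if $E[u_0,u_1]\le\ep\le\ep_0$, then \eqref{nlw} has a unique solution on $[0,T]$ with
\[
T=\exp\big(c\,\ep^{-(2+\sqrt2)}\big),
\]
and $\|Z^{\le2}u\|_{LE_g}\le C\ep$ on this interval.
\end{thm}

Now let $F_p(u)=|u|^p$ and $(u_0,u_1)=\ep(f_0,f_1)$. Let $T_\ep$ be the lifespan, and let
\[
T'_\ep=\sup\{T<T_\ep:\ \|u\|_{LE_g([0,T])}\le1\}.
\]
To pass from $T'_\ep$ to $T_\ep$ we use a condition on the boundary.

\smallskip\noindent(H3) One of the following holds:
\begin{itemize}
\item[(a)] $\mathcal K=\emptyset$;
\item[(b)] the boundary condition is Dirichlet, and $\pa_t$ is a timelike Killing field;
\item[(c)] $(M,g)$ is a subextremal Kerr (or Schwarzschild) space-time, in the horizon-penetrating coordinates of \cite{TT,LMSTW}.
\end{itemize}

\begin{thm}\label{main2}
Assume {\rm(H1)} and {\rm(H2)}. Let $(f_0,f_1)\in H^3\times H^2$ have bounded support, and let $\tau_*$ be the blow-up time of \eqref{ode}. Then
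\[
\lim_{\ep\to0}\ep^{2+\sqrt2}\log T'_\ep=\tau_* .
\]
If {\rm(H3)} also holds, then
\[
\lim_{\ep\to0}\ep^{2+\sqrt2}\log T_\ep=\tau_* .
\]
\end{thm}

\begin{rem}
We have $\I1=p2^{p-3}$. Comparison with constants and Jensen's inequality therefore give
\begin{equation}\label{taubd}
c_*(\max A_0)^{1-p}\le\tau_*\le c_*\Big(\frac1{4\pi}\int_{\Sp^2}A_0\Big)^{1-p},\qquad c_*=\frac1{(p-1)(p2^{p-3})^p}.
\end{equation}
Thus $\tau_*<\infty$ exactly when $U\not\equiv0$; no sign condition on the data is needed. If $U$ does not depend on $\om$, then $\tau_*=c_*\|U\|_{L^p(\R)}^{-\kappa}$.
\end{rem}

\begin{rem}
On every space-time as above, the data with $U\equiv0$ form a proper linear subspace (Remark \ref{nonzero}). So the exponent in Theorem \ref{main1} cannot be improved on any of them. Without (H3), we prove that the solution blows up or becomes large at the stated time, but we do not exclude that it continues as a large solution.
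\end{rem}

Section \ref{s4} contains the linear estimates, and Section \ref{s5} the proof of Theorem \ref{main1}. In Section \ref{s6} we study the radiation field and equation \eqref{ode}. The lower and upper bounds in Theorem \ref{main2} are proved in Sections \ref{s7} and \ref{s8}. Examples are discussed in Section \ref{s9}.

\section{Space-time estimates}\label{s4}

All constants in this section are independent of $T\ge1$. Put
\[
[v](t,r)=r\|v(t,r\,\cdot)\|_{L^2(\Sp^2)}.
\]
For $l\ge j_0$, let $\mu_l$ be the measure $2^{-l}dt\,dr$ on $[0,T]\times I_l$. Let $\mathcal M$ consist of the $\mu_l$ and of the measures $dr$ on $\{t\}\times[R,\infty)$, $t\in[0,T]$. Define
\[
\|v\|_{S^\be}=\sup_{\mu\in\mathcal M}\|[v]\|_{L^\be(\mu)},\qquad b_j(F)=\int\|r^pF(t,r\,\cdot)\|_{L^2(\Sp^2)}\,d\mu_j .
\]
The norm $S^2$ is the usual energy and local energy norm of an undifferentiated function in $r\ge R$. Integration in $r$ gives
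\begin{equation}\label{trace}
[v](t,r)^2\le2\|v(t)\|_{L^2(|x|\ge r)}\|\pa_rv(t)\|_{L^2(|x|\ge r)},
\end{equation}
so that $\|v\|_{S^\infty}^2\les\|v\|_{S^2}\|\nabla v\|_{L^\infty L^2}$. The intermediate norms $S^\be$ are estimated by H\"older's inequality.

\subsection{Estimates for $P_0$}
For functions on $[0,T]\times\R^3$, let
\begin{gather*}
\|v\|_{LE}=\|\pa v\|_{L^\infty L^2}+\sup_{j\ge0}2^{-j/2}\big\||\pa v|+|v|/r\big\|_{L^2L^2(r\in I_j)},\\
\|F\|_{LE^*}=\inf_{F=F'+\sum_{j\ge0}F_j}\Big(\|F'\|_{L^1L^2}+\sum_j2^{j/2}\|F_j\|_{L^2L^2}\Big),\\
\|F\|_*=\sup\Big\{\Big|\iint F\phi\,dV_{g_0}\Big|:\ \|\phi\|_{LE}\le1,\ \phi(T)=0\Big\},
\end{gather*}
where $F_j$ is supported in $r\in I_j$. Multiplication by a bounded function with gradient $O(1/r)$ preserves $\dot H^1$, by Hardy's inequality. Hence $\|F\|_*\les\|F\|_{L^1\dot H^{-1}}$. We write $GF$ for the solution of $P_0v=F$ with zero data.

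\begin{lem}\label{lin}
If $P_0v=F$ with data $(v_0,v_1)$, then
\begin{align}
\|v\|_{LE}&\les\|\nabla v_0\|_{L^2}+\|v_1\|_{L^2}+\|F\|_{LE^*},\label{le1}\\
\|v\|_{S^2}&\les\|v_0\|_{L^2}+\|v_1\|_{\dot H^{-1}}+\|F\|_*.\label{le0}
\end{align}
\end{lem}
\begin{proof}
Estimate \eqref{le1} is the local energy estimate for small perturbations of $m$; see \cite{MS} and \cite[Lemma 5.8]{W}. It also holds backward in time. As in \cite{LMSTW,W}, \eqref{le0} follows by duality. Given $H$ with $\|H\|_{LE^*}\le1$, solve $P_0\phi=H$ with zero data at $t=T$, so that $\|\phi\|_{LE}\les1$. Then $\iint vH\,dV_{g_0}$ equals $\iint F\phi\,dV_{g_0}$ plus an integral over $t=0$. The latter is bounded by $(\|v_0\|_{L^2}+\|v_1\|_{\dot H^{-1}})\|\pa\phi(0)\|_{L^2}$.
\end{proof}

\begin{lem}\label{annulus}
Let $F$ be supported in $r\in I_j$, and let $2\le\be<\infty$. Then
\[
\|GF\|_{S^\be}\les2^{j/\be-j/p}b_j(F),\qquad\|[GF]\|_{L^\be(\mu_l)}\les2^{\min(j,l)/\be-j/p}b_j(F).
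\]
\end{lem}
\begin{proof}
Let $\Pi_k$, $k\in\mathbb Z$, be Littlewood--Paley projections to frequency $2^{-k}$. By \eqref{trace} and Bernstein's inequality, for $r\in I_j$,
\[
\|\Pi_kh(r\,\cdot)\|_{L^2(\Sp^2)}\les\min(2^{-j-k/2},2^{-3k/2})\|h\|_{L^2}.
\]
By duality and \eqref{num},
\[
d_k:=\|\Pi_kF\|_{L^1L^2}\les2^{-j/p-k/2}\min(1,2^{j-k})\,b_j(F).
\]
For $v_k=G\Pi_kF$, Lemma \ref{lin} and \eqref{trace} give
\[
\|v_k\|_{S^2}\les2^kd_k,\qquad\|[v_k]\|_{L^2(\mu_l)}\les2^ld_k,\qquad\|v_k\|_{S^\infty}\les2^{k/2}d_k.
\]
Hence $\|v_k\|_{S^\be}\les2^{k/2+k/\be}d_k$ and $\|[v_k]\|_{L^\be(\mu_l)}\les2^{k/2+(l-|k-l|)/\be}d_k$. Summing in $k$ proves both claims.
\end{proof}

The annuli are added by the following standard fact from real interpolation.

\begin{lem}\label{sum}
Let $1\le\be_0<\be<\be_1<\infty$. If $\|f_j\|_{L^{\be_i}(\mu)}\le c_j2^{j/\be_i-j/\be}$ for $i=0,1$, then $\|\sum_jf_j\|_{L^\be(\mu)}\les\|c\|_{\ell^\be}$, uniformly in the measure $\mu$.
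\end{lem}
\begin{proof}
Let $f^*$ be the decreasing rearrangement of $\sum|f_j|$. Split the sum at $j=n$ and apply Chebyshev's inequality to each part. For some $\theta>0$ this gives
\[
2^{n/\be}f^*(2^{n+1})\le2^{\frac n\be-\frac n{\be_0}}\sum_{j\le n}\|f_j\|_{\be_0}+2^{\frac n\be-\frac n{\be_1}}\sum_{j>n}\|f_j\|_{\be_1}\le\sum_j2^{-\theta|j-n|}c_j .
\]
Now take the $\ell^\be$ norm in $n$.
\end{proof}

Lemmas \ref{annulus} and \ref{sum} give the estimate on which the paper rests.

\begin{thm}[Space-time estimates]\label{key}
If $F$ is supported in $r\ge R$, then
\begin{align}
\|GF\|_{S^p}&\les\Big(\sum_jb_j(F)^p\Big)^{1/p},\label{k1}\\
\|[GF]\|_{L^p(\mu_l)}&\les\Big(\sum_{j\le l}b_j(F)^p\Big)^{1/p}+\sup_jb_j(F).\label{k2}
\end{align}
\end{thm}

\subsection{Estimates for $P$}
\begin{prop}\label{full}
Let $Pu=F$, and put $\mathcal E=E[u_0,u_1]+\|Z^{\le2}F\|_{L^1L^2}$. For $|a|\le2$,
\[
\|\Omega^au-G(\one_{r\ge R}\Omega^aF)\|_{S^p}\les\mathcal E .
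\]
If $F=0$ and the data have bounded support, then $\|\Omega^au\|_{S^2}$ is also bounded uniformly in $T$.
\end{prop}
\begin{proof}
We have $P_0(\psi\Omega^au)=\one_{r\ge R}\Omega^aF+H$, where
\[
H=[P,\psi]\Omega^au+(\psi-\one_{r\ge R})\Omega^aF+\psi[P,\Omega^a]u.
\]
The first two terms are supported in $R/2\le r\le R$. By \eqref{ZLE}, their norms $\|\cdot\|_{LE^*}$ and $\|\cdot\|_*$ are $O(\mathcal E)$.

Since $g_1$ is radial, the third term is a sum of terms $c_1\pa^2\Omega^bu$ and $c_2\pa\Omega^bu$, with $|b|\le1$, $|c_1|\les\de/r$ and $|\pa c_1|+|c_2|\les\de/r^2$. As $\sum\de(2^j)<\infty$, its $LE^*$ norm is $O(\mathcal E)$. To bound its $\|\cdot\|_*$ norm, move one derivative of $\pa^2$ onto $c_1\phi\sqrt{|g_0|}$. There is no boundary term at $t=T$. The one at $t=0$ is bounded by $\|\pa\Omega^bu(0)\|_{L^2}\|\phi(0)/r\|_{L^2}$. Thus $GH$ is $O(\mathcal E)$ in $S^2$ and in $S^\infty$, and hence in $S^p$.

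It remains to consider the homogeneous solution with data $(v_0,v_1)=\psi\Omega^a(u_0,u_1)$. The data $(v_0,0)$ contribute $O(\|v_0\|_{H^1})$ to $S^2\cap S^\infty$. The data $(0,\Pi_kv_1)$ contribute $O(2^{k/2+k/\be}\|\Pi_kv_1\|_{L^2})$ to $S^\be$. By Lemma \ref{sum}, their sum is bounded in $S^p$ by
\[
\big\|2^{k/2+k/p}\|\Pi_kv_1\|_{L^2}\big\|_{\ell^p}\les\|v_1\|_{\dot H^{-1/2-1/p}}.
\]
The last assertion follows from \eqref{le0}, because compactly supported $L^2$ functions belong to $\dot H^{-1}(\R^3)$.
\end{proof}

\section{Existence up to the sharp order}\label{s5}

Let $\|u\|_X=\|Z^{\le2}u\|_{LE_g}+\|\Omega^{\le2}u\|_{S^p}$. By Sobolev's inequality, $\|u\|_{L^\infty}\les\|u\|_X$. The nonlinear estimates are similar to those of \cite{LMSTW,W}.

\begin{lem}\label{nl}
If $\|u\|_X$ is small, then
\[
\|Z^{\le2}F_p(u)\|_{L^1L^2}\les\|u\|_X^p,\qquad b_j(\Omega^{\le2}F_p(u))\les\min(1,2^{-j}T)\|u\|_X^p.
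\]
\end{lem}
\begin{proof}
Normalize the estimates by $\|u\|_X$, and let $\Lambda=[Z^{\le2}u]$. The terms $\pa Z^{\le1}u$ are bounded in $S^2\cap S^\infty$ by $\|Z^{\le2}u\|_{LE_g}$. So $\|\Lambda\|_{L^p(\mu)}\les1$ for all $\mu\in\mathcal M$. We have
\[
|Z^{\le2}F_p(u)|\les|u|^{p-1}|Z^{\le2}u|+|u|^{p-2}|Z^{\le1}u|^2.
\]
The embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$ on $\Sp^2$ give $\|r^pZ^{\le2}F_p(u)\|_{L^2(\Sp^2)}\les\Lambda^p$. This proves the second estimate.

It also gives
\[
\|Z^{\le2}F_p(u)(t)\|_{L^2(r\in I_j)}\les2^{j(1-p)}\|\Lambda\|^p_{L^{2p}(I_j)}\les2^{j(1-p)}\big(\|\Lambda\|_{L^p(I_j)}+\|\pa_r\Lambda\|_{L^2(I_j)}\big)^p.
\]
The function $t\mapsto\|\pa_r\Lambda\|_{L^2(I_j)}$ is $O(1)$ in $L^\infty$ and $O(2^{j/2})$ in $L^2$. So the time integral of the right side is $O(2^{j(2-p)})$, which is summable in $j$.

In $r\le R$, the same embeddings in three dimensions give $\|Z^{\le2}F_p(u)\|_{L^2}\les\|\pa^{\le2}u\|^p_{L^2(r\le R)}$. The last norm is bounded in $L^2_t\cap L^\infty_t$, and $p>2$.
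\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $u^{(0)}$ solve the homogeneous problem, and let $Pu^{(n+1)}=F_p(u^{(n)})$, all with data $(u_0,u_1)$. For $T\ge2$, \eqref{ZLE}, Proposition \ref{full}, \eqref{k1} and Lemma \ref{nl} give
\[
\|u^{(n+1)}\|_X\le C\ep+C(\log T)^{1/p}\|u^{(n)}\|_X^p.
\]
If $\ep^\kappa\log T$ is small enough, all iterates satisfy $\|u^{(n)}\|_X\le2C\ep$. They are then uniformly bounded. Since $F_p$ is locally Lipschitz, the energy inequality and the usual Picard argument show that they converge in $C([0,T];H^1)$, and give uniqueness. The limit inherits the bound in $X$, and the linear theory gives $\pa^{\le3}u\in C_tL^2_x$.
\end{proof}

\section{The radiation field and the limiting equation}\label{s6}

\subsection{The radiation field}
By \eqref{q1}, for $h\ge0$ and $\mu\in\mathcal M$ we have
\begin{equation}\label{push}
\int h(q)\,d\mu\les\int_\R h(s)\,ds.
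\end{equation}

\begin{prop}\label{rad}
Let $Pv=0$, with data in $H^3\times H^2$ of bounded support. There is $U\in L^p(\R;H^2(\Sp^2))$ such that, with $T=\infty$,
\[
\lim_{\rho\to\infty}\big\|\one_{r\ge\rho}\big(v-r^{-1}U(q,\om)\big)\big\|_{S^p}=0.
\]
\end{prop}
\begin{proof}
Let $\Psi=rv$, and take $\rho\ge R$ beyond the support of the data. In $r\ge\rho$, the equation and (H1) give
\[
|L\uL\Psi|+|\uL L\Psi|\les e:=r^{-1}|\Omega^{\le2}v|+\de(r)|\pa\pa^{\le1}v|.
\]
By \eqref{ZLE} and the $S^2$ bound in Proposition \ref{full},
\[
\int_\rho^\infty\|e\|_{L^2(dt\,d\om)}\,dr\les\rho^{-1}+\eta(\rho).
\]
Integrating along $L$, we find that $\uL\Psi$ converges along the rays to a function $-2U'(q,\om)$, with $U'\in L^2(\R\times\Sp^2)$. In $r\ge\rho$, Minkowski's inequality shows that $|\uL\Psi+2U'|$ is dominated by a function of $(q,\om)$ with $L^2$ norm $O(\rho^{-1}+\eta(\rho))$. Integrating along $\uL$ from $t=0$, we find in the same way that $|L\Psi|$ is dominated by an equally small function that is constant along $\uL$. Hence
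\begin{equation}\label{dconv}
\pa_{t,r}\Psi-U'(q,\om)\,\pa_{t,r}q\to0\quad\text{as }\rho\to\infty,
\end{equation}
uniformly in $L^2(dt\,d\om)$ on the cylinders $r=\text{const}\ge\rho$, and uniformly in $L^2(dr\,d\om)$ on the sets $\{t=\text{const},\ r\ge\rho\}$.

Since $\Omega^{\le2}v\in S^2\cap S^p$, there are $r_l\in I_l$ for which $\Psi|_{r=r_l}$ is bounded in $(L^2\cap L^p)(\R;H^2(\Sp^2))$. Here we regard it as a function of $q$, extended by zero. Let $U$ be a weak limit. By \eqref{dconv}, $\pa_sU=U'$.

The function $h=\Psi-U(q,\om)$ is bounded in $L^2(dr\,d\om)$ on time slices, and $\pa_rh\to0$ there as in \eqref{dconv}. Therefore $\one_{r\ge\rho}h/r\to0$ in $S^\infty$. It is bounded in $S^2$, so it tends to zero in $S^p$.
\end{proof}

\begin{rem}\label{nonzero}
Take a nonzero $V\in C_c^\infty(0,1)$, and let $\tilde v=r^{-1}V(q+n)$ with $n$ large. On its support $r\simeq t+n$, and \eqref{q2} gives $|P\tilde v|\les\de(r)r^{-2}$. Thus $\|P\tilde v\|_{L^1L^2}\to0$ as $n\to\infty$. By (H2), the solution with the same data as $\tilde v$ stays close to it in energy. By \eqref{dconv}, its radiation field is nonzero for large $n$.
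\end{rem}

\subsection{The limiting equation}
Put $B=\I A$, so that $B=B_0+\int_0^\tau\I(B^p)$ with $B_0=\I A_0$. We use Moser's inequality
\begin{equation}\label{moser}
\||f|^p\|_{H^2(\Sp^2)}\les\|f\|_{L^\infty}^{p-1}\|f\|_{H^2(\Sp^2)}.
\end{equation}
It shows that $A_0\in H^2$. The operator $\I$ commutes with rotations and is bounded on $L^2$ and $C(\Sp^2)$. The Picard iterates for \eqref{ode} increase to $A$, so \eqref{moser} and Gronwall's inequality bound $A$ and $B$ in $H^2$ on compact subsets of $[0,\tau_*)$.

We need to know that the blow-up of $A$ cannot be confined to a small part of the sphere. The proof is by moving spheres, following Ye's argument for the Yamabe flow \cite{Ye}; see \cite{Li} for the integral form of the method.

\begin{lem}\label{harnack}
If $U\not\equiv0$, then $\max B(\tau)\le C\min B(\tau)$ for $\tau<\tau_*$, and
\[
\int_{\Sp^2}A(\tau,\om)\,d\om\ge c\,(\tau_*-\tau)^{-1/(p-1)}.
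\]
\end{lem}
\begin{proof}
The function $B_0$ is positive. It is also Lipschitz, since $\Omega A_0\in L^\be$ for all $\be<\infty$, and $\I$ maps $L^\be$ to $L^\infty$ for large $\be$.

Choose any pole, and write $\om=(\sech s\,e^{i\varphi},-\tanh s)$. Then $d\om=\sech^2s\,ds\,d\varphi$ and
\[
1-\om\cdot\om'=\sech s\,\sech s'\,\big(\cosh(s-s')-\cos(\varphi-\varphi')\big).
\]
Let $\alpha=3-p$. Since $\alpha p=2-\alpha$, the function $f=(\sech s)^\alpha B$ solves
\[
f=f_0+\int_0^\tau k*f^p,\qquad k(s,\varphi)=\tfrac1{4\pi}(\cosh s-\cos\varphi)^{-\alpha}.
\]
For $s_0\in\R$, consider the convex cone of nonnegative functions with
\begin{equation}\label{refl}
f(2s_0-s,\varphi)\le f(s,\varphi)\quad\text{for all }s\ge s_0.
\end{equation}
It is preserved by $f\mapsto f^p$. It is preserved by convolution with $k$, because $k$ is even in $s$ and decreasing in $|s|$. By Picard iteration, \eqref{refl} holds for all $\tau<\tau_*$ if it holds for $f_0$.

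Now $\pa_s\log f_0=-\alpha\tanh s+O(\sech s)$ is positive for $s\le-S$, with $S$ independent of the pole. This gives \eqref{refl} for $f_0$ when $s_0\le s\le-S$. For $s\ge-S$ we have $\sech(2s_0-s)/\sech s\le2e^{2s_0+2S}$. So \eqref{refl} holds for $f_0$ with a sufficiently negative $s_0$ that is independent of the pole.

It follows that $B(\tau;2s_0-s,\varphi)\le e^{2\alpha|s_0|}B(\tau;s,\varphi)$ for $s\ge s_0$. As $s$ runs over $[s_0,\infty)$, the distance between these two points runs over $[0,\pi)$. Every pair of non-antipodal points is therefore of this form for some pole. This proves the first claim.

Finally, $\max B\to\infty$ as $\tau\to\tau_*$, and $\pa_\tau B\le\I1\cdot(\max B)^p$. So $\max B\gtrsim(\tau_*-\tau)^{-1/(p-1)}$. The second claim follows from $\int B=\I1\cdot\int A$.
\end{proof}

\section{Long time asymptotics}\label{s7}

Here $F_p(u)=|u|^p$ and the data are $\ep(f_0,f_1)$. Fix $0<\tau_1<\tau_*$, and put
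\[
N=\ep^{-\kappa},\qquad T=e^{\tau_1N},\qquad J=\lceil\log_2T\rceil+2.
\]
Constants may depend on $\tau_1$ and $(f_0,f_1)$. By finite speed of propagation, $u$ vanishes for $r\ge2t+C$.

For $R\le r<2^{J+1}$, define the approximate solution
\[
\ua=\ep r^{-1}\U,\qquad\U=U(q,\om)+N^{-1/p}\mathcal V,\qquad\mathcal V=\one_{1\le q\le r}\,q^{-1/p}B\Big(\frac{\log q}N,\om\Big),
\]
and let $\ua=0$ for larger $r$. Note that $\ep N^{-1/p}=\ep^p$. In this range $N^{-1}\log q\le\tau_1+o(1)$, so \eqref{push} gives
\begin{equation}\label{appbd}
\|[\Omega^{\le2}\ua]\|_{L^p(\mu_l)}\les\ep .
\end{equation}

\subsection{The approximate solution}
In this subsection the functions are defined for all $t\ge0$, and the time interval may be arbitrarily long.

\begin{lem}\label{conc}
Let $\ep\to0$ and $j\to\infty$, with $j\le J$ and $N^{-1}\log2^j\to\tau$. Then, uniformly for $r\in I_j$ and $\om\in\Sp^2$, and for each $\ga>0$,
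\[
\int_0^\infty|\U|^p\,dt\to A(\tau,\om),\qquad\int_{|t-r|\ge\ga2^j}\|\U\|^p_{L^\infty(\Sp^2)}\,dt\to0.
\]
\end{lem}
\begin{proof}
For fixed $r\in I_j$ we have $dt=(1+o(1))dq$, and $q(0,r)\to-\infty$. In $L^p(dq;L^\infty(\Sp^2))$, the function $U$ is small on $|q|\ge Q$ when $Q$ is large. The function $N^{-1/p}\mathcal V$ tends to zero in this space on $q\le Q$, and also on $q\ge\ga2^{j-1}$. Since $|t-r|\ge\ga2^j$ implies $|q|\ge\ga2^{j-1}$ for large $j$, this proves the second claim. It also shows that the two summands of $\U$ separate:
\[
\int|\U|^pdq=A_0+\frac1N\int_1^rB\Big(\frac{\log q}N\Big)^p\frac{dq}q+o(1)=A\Big(\frac{\log r}N\Big)+o(1).\qedhere
\]
\end{proof}

The next lemma says that $\ua$ reproduces itself under iteration.

\begin{lem}\label{consist}
Uniformly for $j_0\le l\le J$,
\[
\big\|\big[G(\one_{r\ge R}|\ua|^p)-\ep^pr^{-1}\mathcal V\big]\big\|_{L^p(\mu_l)}=o(\ep).
\]
\end{lem}
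\begin{proof}
\emph{Step 1: decomposition.} For $a\in C(\Sp^2)$, let $V[a](s,\om)=0$ for $s\le0$, and
\[
V[a](s,\om)=\frac{s^{-1/p}}{4\pi}\int_{s/2<1-\om\cdot\om'\le s}(1-\om\cdot\om')^{p-3}a(\om')\,d\om',\qquad s>0.
\]
This function is supported in $0\le s\le4$ and is bounded by $C\|a\|_{L^\infty}$. Moreover $\sum_{j\in\mathbb Z}2^{-j/p}V[a](2^{-j}s)=s^{-1/p}\I a$ for $s>0$. By \eqref{num}, $V[a](\cdot,\om)$ is the density of the image of the measure
\begin{equation}\label{image}
\tfrac1{4\pi}\Theta(y)\,dy,\qquad\Theta(y)=\one_{1\le|y|<2}\,|y|^{-p}a(y/|y|),
\end{equation}
under the map $y\mapsto|y|-\om\cdot y$.

Let $F^j=\one_{I_j}(r)r^{-p}|\U|^p$ for $j_0\le j\le J$, and $F^j=0$ otherwise. By \eqref{appbd}, $b_j(F^j)\les1$. The function to be estimated is $\ep^p\sum_{j\ge-2}D_j$, where
\[
D_j=GF^j-r^{-1}\one_{1\le q\le r}\,2^{-j/p}V\Big[A\Big(\frac{\log q}N\Big)\Big](2^{-j}q,\om).
\]
By Lemma \ref{annulus} and \eqref{push},
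\begin{equation}\label{Dbd}
\|[D_j]\|_{L^\be(\mu_l)}\les2^{\min(j,l)/\be-j/p},\qquad2\le\be\le4.
\end{equation}
We claim that
\begin{equation}\label{claim}
\|[D_j]\|_{L^p(\mu_l)}\to0\quad\text{as }\ep\to0,\ j\to\infty,\ l-j\to\infty,\ l\le J.
\end{equation}

Assume this for the moment. Given $\ga>0$, there is $n$ such that the norm in \eqref{claim} is at most $\ga^2$ for $n\le j\le l-n$ and small $\ep$. Interpolating with \eqref{Dbd}, we obtain the hypothesis of Lemma \ref{sum} for these $j$, with $\be=p$ and $c_j\les\ga$. By \eqref{Dbd}, the other $j$ contribute $O(n)$. So the sum is $O(\ga J^{1/p}+n)$. Since $\ep^pJ^{1/p}\simeq\ep$, the lemma follows.

To prove \eqref{claim}, we may assume that $N^{-1}\log2^j\to\tau$. Put $a=A(\tau)$. By the continuity of $A$, the second term of $D_j$ may be replaced by $r^{-1}2^{-j/p}V[a](2^{-j}q,\om)$, with an error $o(1)$.

\emph{Step 2: smoothing the source.} Let $\Theta$ be as in \eqref{image}. For $0<\ga<1$, choose uniformly bounded $\Theta_\ga\in C_c^\infty(1<|y|<2)$ with $\|\Theta_\ga-\Theta\|_{L^2}\le\ga$. Take $0\le\varrho\in C_c^\infty(0,1)$ with $\int\varrho=1$, and put
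\[
f(t,y)=\Theta_\ga(y)\,\ga^{-1}\varrho\big((t-|y|)/\ga\big),\qquad\tilde F(t,x)=2^{-j(p+1)}f(2^{-j}t,2^{-j}x).
\]
Then $b_j(\tilde F)\les1$. If $\|\phi\|_{LE}\le1$ and $r\in I_j$, then Cauchy--Schwarz and \eqref{trace} give
\[
\|\phi(t,r\,\cdot)\|_{L^2(\Sp^2)}\les2^{-j/2},\qquad\|\phi(t,r\,\cdot)-\phi(t',r\,\cdot)\|_{L^2(\Sp^2)}\les2^{-j}|t-t'|^{1/2}.
\]
By Lemma \ref{conc}, both $\iint F^j\phi\,dV_{g_0}$ and $\iint\tilde F\phi\,dV_{g_0}$ are therefore equal to
\[
\int_{r\in I_j}r^{-p}a(\om)\,\phi(r,x)\,dx+\big(o(1)+O(\ga^{1/2})\big)2^{j/2-j/p},
\]
uniformly in $\phi$. This bounds $\|F^j-\tilde F\|_*$. We interpolate \eqref{le0} with the case $\be=4$ of Lemma \ref{annulus}. For some $\theta>0$, this gives
\begin{equation}\label{st2}
\limsup\|G(F^j-\tilde F)\|_{S^p}\les\ga^\theta.
\end{equation}

\emph{Step 3: propagation.} Fix $\ga$. Let $w$ be the forward solution of $(\pa_t^2-\Delta)w=f$, and let $W(s,x)=w(s+r,x)$. Then
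\[
\Delta W-2(\pa_r+r^{-1})W_s=-f(s+r,x).
\]
By Kirchhoff's formula, $W$ is supported in $0\le s\le5$. For $r\ge4$, the function $rW$ is smooth in $(s,1/r,\om)$ up to $1/r=0$, where it equals
\[
V_\ga(s,\om)=\frac1{4\pi}\int f(s+\om\cdot y,y)\,dy.
\]
Hence $W$ and its $s$-derivatives satisfy
\[
|W|\les\jr^{-1},\quad|\nabla W|\les\jr^{-2},\quad|\nabla^2W|+|(\pa_r+r^{-1})W|\les r^{-1}\jr^{-2}.
\]

Rescale by setting $g^j(t,x)=g_0(2^jt,2^jx)$ and $q^j(t,r)=2^{-j}q(2^jt,2^jr)$, and let $w^j=W(q^j,x)$. This function is locally $H^2$. Its data vanish, since $q^j(0,r)\le0$. We have
\[
\Box_{g^j}w^j=g^j(dq^j,dq^j)W_{ss}+2(g^j)^{\alpha i}\pa_\alpha q^j\,\pa_iW_s+(\Box_{g^j}q^j)W_s+\Box_{g^j}W,
\]
where $s$ is frozen in the last term. The principal part is $2q^j_r(\pa_r+r^{-1})W_s+\Delta W$. So \eqref{q1} and \eqref{q2} give
\[
\big|\Box_{g^j}w^j+f(q^j+r,x)\big|\les\Big(\frac{\de(2^jr)}{r\jr}+\frac{\eta(2^jr)}{r\jr^2}\Big)\one_{0\le q^j\le5}.
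\]
The right side tends to zero in $L^1L^2$. For bounded $t$ this follows by dominated convergence. For large $t$, it is supported in a shell of bounded width with $r\simeq t$, so its $L^2$ norm is $O(\de(2^jt)t^{-1}+\eta(2^jt)t^{-2})$. The time integral of this is $O(\eta(2^j))$. Also $f(q^j+r,x)\to f(t,x)$ in $L^1L^2$.

Undo the scaling, and put $\tilde w=2^{-j(p-1)}W(2^{-j}q,2^{-j}x)$. By \eqref{le1},
\[
\|\pa(G\tilde F-\tilde w)\|_{L^\infty L^2}=o(2^{-j/2-j/p}).
\]
Both $G\tilde F$ and $\tilde w$ are $O(2^{j/2-j/p})$ in $S^2$. By \eqref{trace}, their difference is $o(2^{-j/p})$ in $S^\infty$, and so it is $o(1)$ in $S^p$.

Since $l-j\to\infty$, the difference $\tilde w-r^{-1}2^{-j/p}V_\ga(2^{-j}q,\om)$ contributes $o(1)$ on $\mu_l$. Finally, $V_\ga(\cdot,\om)$ is a mollification of the density of the image of $\frac1{4\pi}\Theta_\ga\,dy$ under $y\mapsto|y|-\om\cdot y$. So $V_\ga$ is uniformly bounded and supported in $[0,5]$, and $V_\ga\to V[a]$ in $L^1(ds)$ for each $\om$ as $\ga\to0$. Thus $V_\ga\to V[a]$ in $L^p(ds\,d\om)$. Together with \eqref{push} and \eqref{st2}, this proves \eqref{claim}.
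\end{proof}

\subsection{The lower bound in Theorem \ref{main2}}
\begin{prop}\label{asym}
For small $\ep$, the solution exists on $[0,T]$, and $\|u\|_X\les\ep$. As $\ep\to0$ and $l\to\infty$ with $l\le J$,
\begin{equation}\label{close}
\big\|\,\|r(u-\ua)\|_{L^\infty(\Sp^2)}\big\|_{L^p(\mu_l)}=o(\ep).
\end{equation}
\end{prop}
\begin{proof}
Suppose that $u$ exists on $[0,T']$, where $2\le T'\le T$, and that $\|u\|_X\le C_*\ep$ there. We show that $\|u\|_X\le C_1\ep$ with $C_1$ independent of $C_*$, provided that $\ep$ is small in terms of $C_*$. Theorem \ref{main1} and a continuity argument then give existence on $[0,T]$. Below, all norms are taken over $[0,T']$, and $C$ is independent of $C_*$. For $j_0\le l\le J$, put
\[
e_l=\|[u-\ua]\|_{L^p(\mu_l)},\quad y_l=\big\|\|ru\|_{L^\infty(\Sp^2)}\big\|_{L^p(\mu_l)},\quad z_l=\|[\Omega^{\le2}u]\|_{L^p(\mu_l)}.
\]

Let $v$ be the linear solution with data $(f_0,f_1)$. Apply Proposition \ref{full} and Lemma \ref{nl} to $u-\ep v$, and use Lemma \ref{consist}. We obtain
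\[
u-\ua=\ep\big(v-r^{-1}U(q,\om)\big)+G\big(\one_{r\ge R}(|u|^p-|\ua|^p)\big)+o(\ep),
\]
where the error is measured in each $L^p(\mu_l)$, uniformly in $l\le J$. By \eqref{appbd} and H\"older's inequality, $b_j(|u|^p-|\ua|^p)\le C(C_*\ep)^{p-1}e_j$. Hence \eqref{k2} and Proposition \ref{rad} show that $x_l=(e_l/\ep)^p$ satisfies
\[
x_l\le\sigma_l+o(1)+CC_*^\kappa N^{-1}\sum_{j\le l}x_j,
\]
with a fixed sequence $\sigma_l\to0$. Since $J\les N$, we have $N^{-1}\sum_{l\le J}\sigma_l\to0$. Sum the last inequality and apply the discrete Gronwall inequality. This gives
\begin{equation}\label{xl}
N^{-1}\sum_{l\le J}x_l=o(1),\qquad x_l\le\sigma_l+o(1).
\end{equation}

On $\Sp^2$ we have $\|f\|_{L^\infty}^2\les\|f\|_{L^2}\|f\|_{H^2}$. So the left side of \eqref{close} is at most $C(C_*\ep e_l)^{1/2}$, and \eqref{close} follows from \eqref{xl}. We also get $y_l\le C\ep+C(C_*\ep e_l)^{1/2}$. As $\kappa/2<p$, \eqref{xl} and Jensen's inequality then give $\sum_{l\le J}y_l^\kappa\le C$ for small $\ep$.

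By \eqref{moser}, $b_j(\Omega^{\le2}|u|^p)\le Cy_j^{p-1}z_j$. Proposition \ref{full}, Lemma \ref{nl} and \eqref{k2} therefore imply
\[
z_l^p\le C\ep^p+C\sum_{j\le l}y_j^\kappa z_j^p
\]
for small $\ep$. The term $j=l$ can be absorbed, and Gronwall's inequality gives $z_l\le C\ep$. Thus $\sum_jb_j(\Omega^{\le2}|u|^p)^p\le C\ep^p$. Now \eqref{ZLE}, Proposition \ref{full} and \eqref{k1} give $\|u\|_X\le C_1\ep$.
\end{proof}

Since $\tau_1<\tau_*$ is arbitrary, we have proved that $\liminf\ep^\kappa\log T'_\ep\ge\tau_*$. This finishes the proof of Theorem \ref{main2} if $U\equiv0$.

We record one consequence. Combine \eqref{close} with Lemma \ref{conc}, restricted to $\frac54 2^k\le r\le\frac74 2^k$. Uniformly for $T^{1/4}\le2^k\le T/2$, we get
\begin{equation}\label{mass}
\int_{I_k}\int_{r\in I_k}|u|^p\,dx\,dt\ge c\,\ep^p2^{k/p'}\Big(\int_{\Sp^2}A(N^{-1}\log2^k)\,d\om-o(1)\Big),
\end{equation}
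with an absolute constant $c>0$.

\section{Blow-up}\label{s8}

Let $U\not\equiv0$ and $\nu>0$. Suppose that, along a sequence $\ep\to0$, the solution exists on $[0,e^{(\tau_*+2\nu)N}]$. Suppose also that either $\|u\|_{LE_g}\le1$ on this interval, or (H3) holds. We derive a contradiction, which completes the proof of Theorem \ref{main2}.

We use a test function adapted to the critical power, in the spirit of \cite{ISW}. Here it is only an approximate solution, and it gives extra weight to the scales just before $e^{\tau_*N}$. Fix a small $\ga>0$. Constants are independent of $\ga$ unless they carry it as a subscript, and $\ep$ is small in terms of $\ga$.

\subsection{The test function}
Take $0\le\theta\in C_c^\infty(1/2,4)$ with $\theta\ge1$ on $[1,2]$, and put
\[
W(t,x)=\frac1{2r}\int_{t-r}^{t+r}\theta,\qquad f(s)=\frac12\int_s^\infty\theta.
\]
Then $W$ is a smooth nonnegative solution of the flat wave equation, and $W=f(t-r)/r$ for $r\ge4$, $t\ge0$. Let $q_k=(q-q(2^k,2^k))/q_t(2^k,2^k)$. By \eqref{q1},
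\begin{equation}\label{qk}
|\pa^a(q_k-(t-r))|\les\de(2^k)2^{k(1-|a|)}\quad\text{for }|a|\le2,\ r\simeq2^k,\ t\les2^k.
\end{equation}
With $\chi_k=\chi(2^{-k-3}r)$, define
\[
\phi_k=2^{-k/p'}\Big((1-\chi_k)W(2^{-k}t,2^{-k}x)+\chi_k\frac{2^kf(2^{-k}q_k)}{\tilde r}\Big).
\]

We work in the region $r\le3t$, which contains the support of $u$ for large $t$. There $\phi_k\ge0$, and $\phi_k\gtrsim2^{-k/p'}$ when $t\in I_k$. Also $\phi_k$ vanishes unless $2^k\le8t$ and $q\le C2^k$. In particular, on its support either $t\simeq2^k$ or $r\simeq t$. We have, for $|a|\le2$,
\begin{align}
|\pa^a\phi_k|&\les2^{k/p}t^{-1}\big(t^{-|a|}+2^{-k|a|}\one_{|q|\le C2^k}\big),\label{p1}\\
|\Box_g\phi_k|&\les2^{k/p}t^{-2}\big(\de(r)\jr^{-1}+\de(t)2^{-2k}\one_{|q|\le C2^k}\big).\label{p2}
\end{align}
The first bound is immediate from the definition. For $r\le2^{k+3}$, the second follows from $\Box_mW=0$, (H1) and \eqref{qk}. For $r\ge2^{k+3}$, note that a function of $q$ is annihilated by $\Box_{\mathfrak h}$, since $dq$ is null and $\mathfrak h$ is two dimensional. Therefore
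\[
\Box_{m+g_1}\phi_k=-\tilde r^{-1}(\Box_{\mathfrak h}\tilde r)\phi_k=O(\de r^{-2})\phi_k.
\]
The terms containing $g_2$ are $O(\de r^{-1}|\pa^2\phi_k|+\de r^{-2}|\pa\phi_k|)$, and we apply \eqref{p1} to them.

Let $c_k=\ga^{-1/p'}$ if $\tau_*-2\ga\le N^{-1}\log2^k\le\tau_*-\ga$, and $c_k=1$ otherwise. Put
\[
\Phi=\sum_{j_0\le k\le2(\tau_*+\nu)N}c_k\phi_k,\qquad\text{so that}\quad\sum c_k^{p'}\les N.
\]
Choose $\zeta_0\in C_c^\infty(\tau_*/4,\tau_*+\nu)$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ on $[\tau_*/2,\tau_*]$. Let $\zeta(t)=\zeta_0(N^{-1}\log t)$ and $\tilde\Phi=\zeta^{2p'}\Phi$.

For $t\in\operatorname{supp}\zeta$ and $r\le3t$, we have $\Phi\gtrsim t^{-1/p'}$, that is, $\Phi^{1-p'}\les t^{1/p}$. From \eqref{p1}, \eqref{p2} and Lemma \ref{sum} (with $\be=p'$, in the variable $q$), we obtain
\begin{gather}
\int_{r\le3t}\big(|\pa\Phi|+\Phi/t\big)^{p'}dx\les Nt^{2-p'},\qquad\int_{r\le3t}|\Box_g\Phi|^{p'}dx\les_\ga\de(t)^{p'}t^{2-2p'},\label{P1}\\
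\Phi\les_\ga t^{-1/p'},\qquad|\pa^a\Phi|\les_\ga t^{-|a|-1/p'}\quad\text{for }r\le t/2,\ |a|\le2.\label{P2}
\end{gather}
Next,
\[
|\Box_g\tilde\Phi|\les\zeta^{2p'-2}\Big(|\Box_g\Phi|+\frac{|\pa\Phi|+\Phi/t}{Nt}+\frac{\de(r)\Phi}{Nt\jr}\Big).
\]
The last term in parentheses obeys the same integral bound as $\Box_g\Phi$. The powers of $\zeta$ cancel in $|\Box_g\tilde\Phi|^{p'}\tilde\Phi^{1-p'}$. Hence, by \eqref{num},
\begin{equation}\label{cap}
\iint_{r\le3t}|\Box_g\tilde\Phi|^{p'}\tilde\Phi^{1-p'}\le\int_{\operatorname{supp}\zeta}\big(CN^{1-p'}+C_\ga\de(t)^{p'}\big)\frac{dt}t\le CN^{2-p'}+C_\ga .
\end{equation}

\subsection{An upper bound}
We claim that, for a fixed large $R'$,
\begin{equation}\label{upper}
\iint_{r\ge R'}|u|^p\tilde\Phi\,dV_g\le CN^{2-p'}+C_\ga .
\end{equation}
In each case we multiply the equation by a function $\phi\ge0$ and integrate by parts. We then use Young's inequality
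\[
|u\Box_g\phi|\le\tfrac12|u|^p\phi+C|\Box_g\phi|^{p'}\phi^{1-p'}
\]
and \eqref{cap}. In case (a) of (H3), it suffices to take $\phi=\tilde\Phi$.

\emph{The case $\|u\|_{LE_g}\le1$.} Take $\phi=\psi\tilde\Phi$, and apply Young's inequality only to $u\psi\Box_g\tilde\Phi$. Since $p'<2$, the remaining term satisfies
\[
\iint|u|\,|[\Box_g,\psi]\tilde\Phi|\les_\ga\|u\|_{L^2L^2(r\le R)}\|t^{-1/p'}\|_{L^2(1,\infty)}\les_\ga1.
\]

\emph{Case {\rm(b)}.} On functions of $x$ alone, $\Box_g$ is elliptic with no zeroth order term. The function $r^{-1/2}$ is a supersolution for large $r$. By exhaustion, there is a solution $h(x)$ of $\Box_gh=0$ that vanishes on $\pa\mathcal K$, with $0<h\le1$ elsewhere and $1-h\les\jr^{-1/2}$. Elliptic estimates give $|\nabla h|\les\jr^{-3/2}$, and Hopf's lemma gives $h\gtrsim\min(1,\operatorname{dist}(x,\mathcal K))$.

Take $\phi=h\tilde\Phi$. There are no boundary terms, since $u=h=0$ on $\pa\mathcal K$. The only new term is $|\nabla h|^{p'}h^{1-p'}|\pa\tilde\Phi|^{p'}\tilde\Phi^{1-p'}$. It is integrable near $\pa\mathcal K$, because $p'-1<1$. By \eqref{P2} in $r\le t/2$ and \eqref{P1} in $r\ge t/2$, its integral in $x$ is $O_\ga(Nt^{-1-p'/2})$. The integral of this over $t\ge e^{\tau_*N/4}$ tends to zero.

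\emph{Case {\rm(c)}.} Let $t_{\rm BL}$ be the Boyer--Lindquist time, $r_*$ the tortoise coordinate, $r_+$ the horizon radius and $a$ the rotation parameter. As in \cite{LZ} for Schwarzschild space-time, we cut off in retarded time near the horizon. Choose $\sigma=t+\varsigma(r)$ on $r>r_+$, with $\sigma=t_{\rm BL}-r_*$ near $r_+$ and $\sigma=t$ for $r\ge R$. Then $\varsigma$ is bounded below, and it tends monotonically to $+\infty$ as $r\to r_+$. Near $r_+$, with $\vartheta$ the polar angle and $\Sigma=r^2+a^2\cos^2\vartheta$,
\[
g(d\sigma,d\sigma)=\frac{a^2\sin^2\vartheta}\Sigma,\qquad g(d\sigma,dr)=-\frac{r^2+a^2}\Sigma,\qquad\Box_g\sigma=-\frac{2r}\Sigma.
\]
So these three quantities are bounded in $r_+<r\le R$.

Take $\phi=\tilde\Phi(\sigma,x)$ for $r>r_+$, and $\phi=0$ otherwise. It depends only on $(\sigma,r)$. It is supported away from the horizon and within the time of existence. In $r\le R$, \eqref{P2} gives $|\Box_g\phi|^{p'}\phi^{1-p'}\les_\ga\sigma^{-1-p'+1/p}$, which has bounded integral because $dV_g\simeq d\sigma\,dr\,d\om$. The support of $\phi$ meets $t=0$ only near the horizon. The resulting boundary term is $O_\ga(\ep)$, since the data are bounded and $\int|\pa_\sigma\phi|\,|\varsigma'|\,dr\les_\ga1$. This proves \eqref{upper} in all cases.

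\subsection{Conclusion}
Apply \eqref{mass} with $\tau_1=\tau_*-\ga/2$. There are about $\ga N$ indices $k$ with $c_k=\ga^{-1/p'}$. For each of them, Lemma \ref{harnack} gives $\int A(N^{-1}\log2^k)\,d\om\gtrsim\ga^{-1/(p-1)}$. Also $\tilde\Phi\gtrsim c_k2^{-k/p'}$ when $t,r\in I_k$. Since $N\ep^p=N^{2-p'}$, we obtain
\[
\iint_{r\ge R'}|u|^p\tilde\Phi\,dV_g\gtrsim\ga N\cdot\ga^{-1/p'}\cdot\ep^p\ga^{-1/(p-1)}=\ga^{-1/\kappa}N^{2-p'}.
\]
Compare this with \eqref{upper}, and let $\ep\to0$. As $p'<2$, we get $\ga^{-1/\kappa}\le C$, which is false for small $\ga$. Theorem \ref{main2} is proved.\qed

\section{Discussion}\label{s9}

References for the validity of (H1) and (H2) in the following examples are collected in \cite[Section 8]{W}.

\subsection{Schwarzschild and Kerr space-times}
Assumption (H2) holds on Schwarzschild space-time \cite{MMTT} and on slowly rotating Kerr space-times \cite{TT}. On these backgrounds, Theorem \ref{main1} shows that the exponent in the upper bound of \cite{LZ} is the correct one. Theorem \ref{main2} gives $\log T_\ep=(\tau_*+o(1))\ep^{-(2+\sqrt2)}$ for all compactly supported data with nonzero radiation field. Our proofs do not use slow rotation. They apply to any subextremal Kerr space-time for which (H2) is available; see \cite{DRSR} for the underlying decay theory.

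\subsection{Exterior domains and asymptotically Euclidean manifolds}
Nontrapping exterior domains fall under case (b) of (H3). Nontrapping asymptotically Euclidean manifolds satisfying (H1) fall under case (a), as do small time-dependent perturbations of Minkowski space. In all these cases both theorems hold with the true lifespan. The geometry enters the constant $\tau_*$ only through the linear radiation field.

\subsection{Minkowski space}
For $g=m$ and $f_0=0$, we have $U(s,\om)=\frac1{4\pi}\int_{\om\cdot y=-s}f_1\,dS$. In particular, for radial $f_1\not\equiv0$, \eqref{taubd} gives the explicit formula
\[
\lim_{\ep\to0}\ep^{2+\sqrt2}\log T_\ep=c_*\Big(\int_\R\Big|\frac12\int_{|s|}^\infty\rho f_1(\rho)\,d\rho\Big|^pds\Big)^{1-p}.
\]

\begin{thebibliography}{99}
\bibitem{DRSR} M. Dafermos, I. Rodnianski and Y. Shlapentokh-Rothman, Decay for solutions of the wave equation on Kerr exterior spacetimes III, Ann. of Math. 183 (2016).
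\bibitem{DFW} W. Dai, D. Fang and C. Wang, Lifespan of solutions to the Strauss type wave system on asymptotically flat space-times, Discrete Contin. Dyn. Syst. 40 (2020); arXiv:2010.04309.
\bibitem{Ho} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.
\bibitem{ISW} M. Ikeda, M. Sobajima and K. Wakasa, Test function method for blow-up phenomena of semilinear wave equations and their weakly coupled systems, arXiv:1807.03937.
\bibitem{J79} F. John, Blow-up of solutions of nonlinear wave equations in three space dimensions, Manuscripta Math. 28 (1979).
\bibitem{J87} F. John, Existence for large times of strict solutions of nonlinear wave equations in three space dimensions for small initial data, Comm. Pure Appl. Math. 40 (1987).
\bibitem{KK} S. Katayama and H. Kubo, Lower bound of the lifespan of solutions to semilinear wave equations in an exterior domain, arXiv:1009.1188.
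\bibitem{LZ} N.-A. Lai and Y. Zhou, Blow-up and lifespan estimate to a nonlinear wave equation in Schwarzschild spacetime, arXiv:2212.09046.
\bibitem{Li} Y. Y. Li, Remark on some conformally invariant integral equations: the method of moving spheres, J. Eur. Math. Soc. 6 (2004).
\bibitem{Ld} H. Lindblad, Blow-up for solutions of $\Box u=|u|^p$ with small initial data, Comm. Partial Differential Equations 15 (1990).
\bibitem{LMSTW} H. Lindblad, J. Metcalfe, C. D. Sogge, M. Tohaneanu and C. Wang, The Strauss conjecture on Kerr black hole backgrounds, Math. Ann. 359 (2014).
\bibitem{LS} H. Lindblad and C. D. Sogge, Long-time existence for small amplitude semilinear wave equations, Amer. J. Math. 118 (1996).
\bibitem{LW1} M. Liu and C. Wang, The blow up of solutions to semilinear wave equations on asymptotically Euclidean manifolds, arXiv:1912.02540.
\bibitem{LW2} M. Liu and C. Wang, Blow-up for semilinear wave equations on Kerr black hole backgrounds, arXiv:2212.14302.
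\bibitem{MMTT} J. Marzuola, J. Metcalfe, D. Tataru and M. Tohaneanu, Strichartz estimates on Schwarzschild black hole backgrounds, Comm. Math. Phys. 293 (2010).
\bibitem{MS} J. Metcalfe and C. D. Sogge, Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods, SIAM J. Math. Anal. 38 (2006).
\bibitem{MW} J. Metcalfe and C. Wang, The Strauss conjecture on asymptotically flat space-times, SIAM J. Math. Anal. 49 (2017).
\bibitem{TT} D. Tataru and M. Tohaneanu, A local energy estimate on Kerr black hole backgrounds, Int. Math. Res. Not. (2011).
\bibitem{WY} K. Wakasa and B. Yordanov, Blow-up of solutions to critical semilinear wave equations with variable coefficients, arXiv:1807.02772.
\bibitem{W} C. Wang, Long-time existence for semilinear wave equations on asymptotically flat space-times, Comm. Partial Differential Equations 42 (2017); arXiv:1504.05652. Numbering refers to the arXiv version.
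\bibitem{Ye} R. Ye, Global existence and convergence of Yamabe flow, J. Differential Geom. 39 (1994).
\bibitem{Zh} Y. Zhou, Blow up of classical solutions to $\Box u=|u|^{1+\alpha}$ in three space dimensions, J. Partial Differential Equations 5 (1992).
\end{thebibliography}

\end{document}
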